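\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbf A}\newcommand{\bB}{\mathbf B}
\newcommand{\bF}{\mathbf F}\newcommand{\bI}{\mathbf I}
\newcommand{\bJ}{\mathbf J}\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}\newcommand{\bS}{\mathbf S}
\newcommand{\bT}{\mathbf T}\newcommand{\bW}{\mathbf W}
\newcommand{\bX}{\mathbf X}\newcommand{\bY}{\mathbf Y}
\newcommand{\bPi}{\boldsymbol\Pi}
\newcommand{\E}{\mathbb E}
\newcommand{\cy}{\mathfrak c}
\newcommand{\HS}{\mathrm{HS}}
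\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\spr}{spr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[The spectral edge of kernel-based sensor fusion]
{On the spectral edge of kernel-based sensor fusion with arbitrary data and many sensors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the outer edge of the spectrum of alternating diffusion for any
number of sensors and any data distribution. The matrix in question is a
non-normal product of kernel matrices with zero diagonal, subject only to
bounds on their norms and largest entries. When the sensors are independent, we
prove that the nontrivial eigenvalues lie asymptotically in the disc whose
radius is the product of the normalized Hilbert--Schmidt norms of the kernels,
and that they approach every point of its boundary. When the sensors share a
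latent label, we locate the outliers and find the exact threshold at which they
appear. Special cases prove a conjecture of Bordenave, Qiu and Zhang on
bistochastic matrices, and a conjecture of Bordenave, Lelarge and Massouli\'e on
the non-backtracking spectrum of sparse Erd\H{o}s--R\'enyi graphs.
\end{abstract}

\maketitle

\section{Introduction}

A physical or biological system is often recorded by several instruments at
once. Each instrument sees the system together with its own nuisance variables,
and extracting what the recordings have in common is the task of \emph{sensor
fusion} \cite{Lahat}. The classical linear tool is canonical correlation
analysis \cite{Hot}. For data with nonlinear structure, nonparametric canonical
correlation analysis (NCCA) \cite{MWL} and alternating diffusion (AD) \cite{LT}
build one kernel matrix per sensor, multiply these matrices, and read the common
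information from the leading part of the spectrum.

This reading requires knowing the spectrum when the sensors share nothing. Ding
and Wu \cite{DW} studied that question for two sensors recording isotropic
Gaussian noise in high dimension, and they later added low rank signals
\cite{DW2}. Their null analysis uses two special facts: Gaussian Gram matrices
have Haar distributed eigenvectors, and a product of two positive definite
matrices has real spectrum. In \cite{DW} they asked what happens for other
noise distributions, for three or more sensors, for asymmetric kernels, and
under the alternative. With three sensors or an asymmetric kernel the
eigenvalues are complex, and Hermitian methods no longer locate them.

We treat these four questions together, for kernels whose diagonal has been
removed. The answer is explicit and free of the law of the data. For example,
suppose that $r\ge2$ independent sensors use $\kappa$-nearest neighbour kernels
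and that no point is a neighbour of too many others. Then the second largest
eigenvalue of AD has modulus $(1+o(1))\kappa^{-r/2}$.

\subsection{Generic formula for AD}

We observe point clouds $\mathcal X_k=\{\mathbf x_i^k\}_{i=1}^n$,
$k=1,\dots,r$, where the $r$ points with index $i$ are recorded simultaneously.
From $\mathcal X_k$ we build a nonnegative affinity matrix $\bW_k$ by any rule
that commutes with relabelling the points. Heat kernels, adaptive bandwidths and
nearest neighbour graphs are all allowed. We set $\bW_k(i,i)=0$, as El Karoui
and Wu \cite{EW} recommend for noisy data. Dividing each row by its sum gives a
transition matrix $\bX_k$, and the \emph{AD matrix} is
\begin{equation}\label{eq:B}
\bB=\bX_1\bX_2\cdots\bX_r .
\end{equation}
The NCCA matrix $\bX_1\bX_2^\top$ has the same form, with a transposed factor.

\subsection{Mathematical model for the algorithm}\label{sec:model}

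Each sample carries a latent label in $[q]=\{1,\dots,q\}$. Given the labels, all
observations are independent, and the law of $\mathbf x_i^k$ depends only on $k$
and on the label of $i$. The null hypothesis is the case $q=1$. We condition on
the labels, which split $[n]$ into classes $I_1,\dots,I_q$, and we assume that
$n_a:=|I_a|\ge\gamma n$.

The joint law of the kernels does not change if each is relabelled by its own
class-preserving permutation. We may therefore condition on the kernels and keep
only the relabellings random. This leads to the following model, which no longer
refers to data.

Let $\bA_1,\dots,\bA_r$ be deterministic real $n\times n$ matrices, and put
\begin{equation}\label{eq:X}
\bX_k(i,j)=\bA_k\big(\pi_k(i),\pi_k'(j)\big).
\end{equation}
Here $\pi_k$ and $\pi_k'$ are uniformly distributed among the class-preserving
permutations of $[n]$,and the pairs $(\pi_k,\pi_k')$ are independent. Each factor is of one of two
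kinds.
\begin{itemize}
\item A \emph{self-kernel}: $\pi_k'=\pi_k$, and $\bA_k$ has zero diagonal.
\item A \emph{cross-kernel}: $\pi_k'$ is independent of $\pi_k$. Such a factor
describes affinities between two independent point clouds.
\end{itemize}
If $r=1$, the factor must be a cross-kernel. We define $\bB$ by \eqref{eq:B}.
Two families of $q\times q$ matrices govern its spectrum:
\[
\bT_k(a,b)=\frac1{n_a}\sum_{i\in I_a,\,j\in I_b}\bA_k(i,j),\qquad
\bS_k(a,b)=\frac1{n_a}\sum_{i\in I_a,\,j\in I_b}\bA_k(i,j)^2 .
\]
Writing $\spr$ for the spectral radius, we set
\begin{equation}\label{eq:rho}
\bT=\bT_1\cdots\bT_r,\qquad \rho=\spr(\bS_1\cdots\bS_r)^{1/2}.
\end{equation}
If $q=1$, then $\rho=\prod_k\|\bA_k\|_{\HS}$, where
$\|\bA\|_{\HS}^2=n^{-1}\sum_{i,j}\bA(i,j)^2$.

\begin{assumption}\label{ass}
The integers $r,q$ and the constants $\gamma,\delta\in(0,1]$ are fixed. There
are $\mu_1,\dots,\mu_r>0$ with $\mu_1\cdots\mu_r=\rho$ such that, for every $k$,
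\begin{enumerate}
\item[(i)] $\|\bA_k\|\le n^{c_0}\mu_k$;
\item[(ii)] at most $n^{1-\delta}$ entries of $\bA_k$ exceed $\mu_k$ in absolute
value.
\end{enumerate}
Here $c_0=c_0(r,q,\delta)>0$ is a small constant, fixed in the proof.
\end{assumption}

\begin{remark}
For $q=1$ the natural choice is $\mu_k=\|\bA_k\|_{\HS}$. A condition like (ii)
is necessary, because a short cycle of large entries can occur with positive
probability and create a large eigenvalue \cite[Section 1.1]{BQZ}. The matrices
need not be symmetric, sparse, nonnegative or convergent, and their rows may
have very different norms. For instance, the off-diagonal part of the Gaussian
Gram matrix in \cite{DW} satisfies the assumption with probability tending to
one.
\end{remark}

\subsection{Our contribution and relevant existing results}

The closest earlier work is by Bordenave, Qiu and Zhang \cite{BQZ}. They
consider $\bP\bQ$, with $\bP$ a uniform permutation matrix and $\bQ$
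bistochastic. This is our model with $r=q=1$. Under a condition like (ii), and
with at most $\exp(o(\sqrt{\log n}))$ nonzero entries per row of
$\bQ^\top\bQ$, they prove $|\lambda_2|\le(1+o(1))\|\bQ\|_{\HS}$, and they
conjecture the reverse inequality. Upper bounds of the same type are known for
directed configuration models \cite{Coste} and for non-backtracking matrices of
Erd\H{o}s--R\'enyi graphs and block models \cite{BLM}. The matching lower bound
for Erd\H{o}s--R\'enyi graphs is conjectured in \cite{BLM}.

Lower bounds are known in special models. For regular digraphs of growing degree
they follow from the circular law \cite{Cook,LLTTY}, and Bordenave and Zhu
\cite{BZ} recently obtained a lower bound for the directed configuration model.
The radius in \eqref{eq:rho} is also suggested by the formula of Haagerup and
Larsen \cite{HL} for products of centered free variables. However, asymptotic
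freeness over the diagonal \cite{ACDGM} does not determine the eigenvalues of a
non-normal matrix, and strong convergence \cite{BC} bounds the spectral radius
only from above.

Our first contribution is the exact edge, from both sides and in every direction
of the complex plane, for all products satisfying Assumption \ref{ass}. Both
conjectures follow. Our second contribution is the description of the outliers
when $q>1$, which gives the detection threshold of AD.

The proof borrows several ideas. Studying the spectral radius through
$\det(\bI-s\bB)$ is the approach of Bordenave, Chafa\"i and Garc\'ia-Zelada
\cite{BCG}, carried to sparse matrices and sums of permutations in
\cite{Coste2,CLZ}. Self-avoiding walks were used to tame sparse graphs by
Massouli\'e \cite{Mas}. Our expansion into graph sums follows
\cite{Male,ACDGM} and relies on the bound of Mingo and Speicher \cite{MS}. The
new step is to control the determinant up to degree $\log^2n$ with a
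polynomially small error. This gives access to traces of powers far beyond
$\log n$, as the lower bound requires.

\subsection{Notation and organization}

Matrices are written in bold, and Table \ref{tab} lists the main symbols.
Eigenvalues $\lambda_1,\lambda_2,\dots$ are ordered by decreasing modulus.
\emph{With high probability} (w.h.p.) means with probability tending to one as
$n\to\infty$, uniformly over the matrices allowed. The constants $C,c>0$ may
change from line to line.

Section \ref{sec:back} recalls two tools, Section \ref{sec:main} states the
results, and Section \ref{sec:proofs} proves them. Section \ref{sec:disc}
discusses their limits. The technical lemmata are proved in Appendices
\ref{app:A} and \ref{app:B}.

\begin{table}[ht]
\centering
\begin{tabular}{ll}
\toprule
Symbol & Meaning\\
\midrule
$\bJ$, $\bPi=\bI-\bJ$ & orthogonal projection onto class-constant vectors, and its complement\\
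$\bA_k^\circ$, $\bX_k^\circ$ & $\bPi\bA_k\bPi$ and $\bPi\bX_k\bPi$\\
$\bB^\circ$ & the centered product $\bX_1^\circ\cdots\bX_r^\circ$\\
$\bT$, $\rho$ & mean transition matrix and radius, see \eqref{eq:rho}\\
$\|\cdot\|$, $\|\cdot\|_F$ & operator norm and unnormalized Frobenius norm\\
$K$, $t$, $\Lambda$ & $\lfloor\log^2n\rfloor$, $(\log n)^{-1/2}$ and $n^{3c_0}$\\
\bottomrule
\end{tabular}
\caption{Main symbols}\label{tab}
\end{table}

\section{Background}\label{sec:back}

\subsection{Determinants and cycles}

Consider the directed graph on $\mathbb Z_r\times[n]$ with an edge of
\emph{colour} $k$ from $(k,i)$ to $(k+1,j)$ for all $k,i,j$. We call the second
coordinate of a vertex its \emph{sample}. A \emph{cycle} $\cy$ is a closed
directed path with no repeated vertex and no distinguished starting point. It
has $r|\cy|$ edges for an integer $|\cy|$, its \emph{length}.

Give the edge above the weight $\bY_k(i,j)$, and let $w(\cy)$ be the product of
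the weights along $\cy$. The Leibniz formula for the block cyclic matrix with
blocks $s\bY_1,\bY_2,\dots,\bY_r$ gives
\begin{equation}\label{eq:cycle}
\det(\bI-s\bY_1\cdots\bY_r)
=\sum_{\mathcal C}\prod_{\cy\in\mathcal C}\big(-s^{|\cy|}w(\cy)\big),
\end{equation}
where $\mathcal C$ runs over all sets of vertex-disjoint cycles.

\subsection{Graph sums}

\begin{theorem}[{\cite[Theorem 6]{MS}}]\label{thm:MS}
Let $G=(V,E)$ be a connected directed multigraph, with an $n\times n$ matrix
$\bM_e$ on each edge $e=(e_-,e_+)$. Let $f$ be the number of leaves of the tree
obtained by contracting the two-edge-connected components of $G$. Then
\[
\Big|\sum_{\varphi:V\to[n]}\prod_{e\in E}\bM_e\big(\varphi(e_-),\varphi(e_+)\big)\Big|
\le n^{\max(1,f/2)}\prod_{e\in E}\|\bM_e\|.
\]
\end{theorem}

The bound remains true if each $\varphi(v)$ is restricted to a subset of $[n]$,
since we can multiply the matrices by coordinate projections.

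\section{Main results}\label{sec:main}

Theorems \ref{thm:edge} and \ref{thm:out} concern the model of Section
\ref{sec:model} under Assumption \ref{ass}.

\subsection{The edge of the bulk}

We first remove the class-constant vectors.

\begin{theorem}[The circular edge]\label{thm:edge}
Fix $\varepsilon>0$. With high probability,
\begin{enumerate}
\item[(i)] every eigenvalue of $\bB^\circ$ has modulus at most
$\rho\,(1+C/\sqrt{\log n})$;
\item[(ii)] every point of the circle $\{|z|=\rho\}$ is within distance
$\varepsilon\rho$ of an eigenvalue of $\bB^\circ$.
\end{enumerate}
In particular, $\spr(\bB^\circ)/\rho\to1$ in probability.
\end{theorem}

\begin{corollary}[Null law of AD]\label{cor:null}
Let $q=1$, and let $\bA_1,\dots,\bA_r$ be row stochastic and satisfy Assumption
\ref{ass}. Then
\[
\frac{|\lambda_2(\bB)|}{\|\bA_1\|_{\HS}\cdots\|\bA_r\|_{\HS}}\longrightarrow1
\quad\text{in probability.}
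\]
In particular, the conjecture of \cite{BQZ} holds. Namely, let $\bQ$ be
bistochastic, with $n^{o(1)}$ nonzero entries in each row of $\bQ^\top\bQ$.
Suppose that all entries of $\bQ$ outside a set of $n^{1-\delta}$ columns are at
most $\|\bQ\|_{\HS}$. If $\bP$ is a uniform permutation matrix, then
$|\lambda_2(\bP\bQ)|/\|\bQ\|_{\HS}\to1$ in probability.
\end{corollary}

\subsection{Outliers of the AD matrix}

Let $\theta_1,\dots,\theta_q$ be the eigenvalues of $\bT$.

\begin{theorem}[Outliers]\label{thm:out}
Fix $\varepsilon>0$. Suppose that $|\theta_j|\ge(1+\varepsilon)\rho$ for
$j\le q_+$ and $|\theta_j|\le(1-\varepsilon)\rho$ for $j>q_+$. With high
probability,
\begin{enumerate}
\item[(i)] $\bB$ has exactly $q_+$ eigenvalues of modulus larger than
$\rho\,(1+C/\sqrt{\log n})$, and they are of the form
$\theta_j(1+O(n^{-c}))$, $j\le q_+$;
\item[(ii)] every point of the circle $\{|z|=\rho\}$ is within distance
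$\varepsilon\rho$ of an eigenvalue of $\bB$.
\end{enumerate}
\end{theorem}

A non-backtracking walk is an alternating diffusion between two kernels on
half-edges. One kernel crosses an edge, and the other moves to a different
half-edge at the same vertex. This gives the following result. For
Erd\H{o}s--R\'enyi graphs, the limit of $\lambda_1$ and the upper bound on
$|\lambda_2|$ are from \cite{BLM}, and the lower bound is the conjecture made
there.

\begin{corollary}\label{cor:nb}
Consider the configuration model with $n$ half-edges and degrees
$d_v\le n^{o(1)}$. Suppose that $\alpha=n^{-1}\sum_vd_v(d_v-1)\ge1+\varepsilon$.
With high probability its non-backtracking matrix satisfies
\[
\lambda_1=(1+o(1))\,\alpha,\qquad|\lambda_2|=(1+o(1))\sqrt\alpha,
\]
and every point of the circle $\{|z|=\sqrt\alpha\}$ is within $o(\sqrt\alpha)$
of an eigenvalue. The same holds for the Erd\H{o}s--R\'enyi graph
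$G(N,\alpha/N)$ with fixed $\alpha>1$.
\end{corollary}

\subsection{Proof strategy}

Normalize so that $\rho=1$. If all eigenvalues had modulus below
$1-\varepsilon$, then $|\Tr(\bB^\circ)^\ell|\le n(1-\varepsilon)^\ell$. To
contradict this we must understand traces with $\ell\gg\log n$. Their moments
are useless at that length, because rare dense subgraphs, around which a walk
can turn many times, dominate them.

The determinant does not have this problem. By \eqref{eq:cycle} it uses each
vertex at most once, so the moments of its coefficients involve only graphs of
bounded degree. Every departure from a union of isolated cycles costs a power of
$n$ and has only polylogarithmically many possible positions. We deduce that, up
to degree $K$,
\[
\det(\bI-s\bB^\circ)\approx\prod_{\cy}\big(1-s^{|\cy|}w(\cy)\big),
\]
as if all cycles were disjoint.

We then divide by the determinant. Dividing the cofactors bounds the resolvent,
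which gives the upper bound. Dividing the derivative expresses the traces
through sums over single cycles. These sums are nearly independent for different
lengths, so they cannot all be small. A polynomial peaked at one point of the
circle turns this into an eigenvalue near that point.

\subsection{Statistical applications}

Let $r\ge2$, and let sensor $k$ put weight $1/\kappa_k$ on each of the
$\kappa_k$ nearest neighbours of a point, the point itself excluded. Any metric
may be used, and ties are broken at random. Put $\kappa=\kappa_1\cdots\kappa_r$.
To test
\[
\mathbf H_0:\ \mathcal X_1,\dots,\mathcal X_r\text{ are independent},
\]
consider the statistic $\mathbb T=\sqrt\kappa\,|\lambda_2(\bB)|$.

\begin{theorem}\label{thm:test}
Suppose that w.h.p.\ no point is a neighbour of more than $n^{2c_0}$ others,
where $c_0=c_0(r,q,1)$.
\begin{enumerate}
\item[(i)] Under $\mathbf H_0$, we have $\mathbb T\to1$ in probability.
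\item[(ii)] Let $q\ge2$ and let $\kappa\ge2$ be fixed. Suppose that $\bT$
converges in probability to a deterministic matrix with eigenvalues
$1=\theta_1\ge|\theta_2|\ge\cdots$, none of modulus $\kappa^{-1/2}$. Then
$\mathbb T\to\max(1,\sqrt\kappa\,|\theta_2|)$ in probability.
\end{enumerate}
\end{theorem}

Thus AD reveals the shared label exactly when $\kappa|\theta_2|^2>1$, and the
test needs no knowledge of the data distribution. The hypothesis on neighbours
holds automatically for Euclidean data of fixed dimension with distinct
distances and $\kappa_k\le n^{c_0}$, by Stone's cone argument \cite{Stone}.

\section{Proofs of main theorems}\label{sec:proofs}

The exponents $C$ in the factors $\Lambda^C$ below depend only on $r$ and $q$.
We take $c_0$ so small that these factors are absorbed by the negative powers of
$n$ that multiply them. Powers of $K$ and constants depending on $\gamma$ are at
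most $\Lambda$ for large $n$.

\subsection{Key lemmata}

A \emph{block sum} of a matrix is the sum of its entries over some
$I_a\times I_b$. Let $\bar\bA_k=\bJ\bA_k\bJ$ and
$\bF_k=\bJ\bA_k\bPi+\bPi\bA_k\bJ$, so that
$\bA_k=\bA_k^\circ+\bF_k+\bar\bA_k$.

\begin{lemma}\label{lem:dec}
After multiplying each $\bA_k$ by a positive constant, we have
$\rho=1+O(n^{-c})$ and $\bA_k^\circ=\bA_k^\flat+\bA_k^\sharp$, with the
following properties.
\begin{enumerate}
\item[(a)] The matrices $\bA_k^\sharp$, $\bF_k$, $\bar\bA_k$ and the entrywise
powers $(\bA_k^\flat)^{\circ m}$, $1\le m\le K$, have norm at most $\Lambda$.
For a self-kernel, the absolute values of the diagonal entries of each of them
sum to at most $\Lambda$.
\item[(b)] The entries of $\bA_k^\flat$ are at most $1+n^{-c}$ in absolute value.
\item[(c)] The numbers $\|\bA_k^\sharp\|_F^2$, $\|\bF_k\|_F^2$ and the block sums
of $\bA_k^\flat$, $\bA_k^\sharp$, $\bF_k$ are at most $\Lambda n^{1-\delta}$ in
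absolute value.
\item[(d)] Let
$\widehat\bS_k(a,b)=(n_an_b)^{-1/2}\sum_{i\in I_a,j\in I_b}\bA_k^\flat(i,j)^2$.
Then $\widehat\bS=\widehat\bS_1\cdots\widehat\bS_r$ has spectral radius $1$.
\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{app:A}. We use this normalization from now on. We
call $\bA_k^\flat$ \emph{regular}, and $\bA_k^\sharp$ and $\bF_k$
\emph{negligible}. For each colour we also allow one deterministic
\emph{exceptional} matrix, which only has to satisfy the bounds in (a).

\begin{definition}
A \emph{sheet} is a set of vertex-disjoint cycles of total length at most $K$,
in which every edge is decorated with a regular, negligible or exceptional
matrix of its colour. A sheet may also consist of one cycle $\cy$ whose edges
all carry $(\bA_k^\flat)^{\circ m}$, where $m|\cy|\le K$. These edges count as
regular, of \emph{multiplicity} $m$; all other edges have multiplicity one. An
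edge from $(k,i)$ to $(k+1,j)$ decorated with $\bM$ has weight
$\bM(\pi_k(i),\pi_k'(j))$.

A \emph{diagram} is an ordered list of at most four sheets with at most $2qr$
exceptional edges in all. Its weight is the product of its edge weights. It is
\emph{tangled} if it has a negligible edge, or if two different cycles in it
share a vertex. A \emph{shape} $\sigma$ is an orbit of diagrams under
relabelling of the samples by the full symmetric group. We let $\val(\sigma)$ be
the sum of the expected weights of the diagrams in $\sigma$.
\end{definition}

\begin{lemma}\label{lem:diag}
We have $\sum_\sigma|\val(\sigma)|\le\Lambda^C$ and
$\sum_{\sigma\text{ tangled}}|\val(\sigma)|\le n^{-c}$.
\end{lemma}

From now on $w(\cy)$ denotes the weight of $\cy$ when all its edges carry the
regular matrices. Define
\begin{equation}\label{eq:y}
y_{\ell,m}=\sum_{|\cy|=\ell}w(\cy)^m,\qquad y_\ell=y_{\ell,1},\qquad
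H_k=\sum_{\ell m=k}\ell\,y_{\ell,m}.
\end{equation}

\begin{lemma}\label{lem:mom}
Let $p\le4$ and $\ell_im_i\le K$. Then
\[
\E\prod_{i=1}^py_{\ell_i,m_i}
=\sum_{\mathcal P}\prod_{\beta\in\mathcal P}\psi(\beta)+O(n^{-c}),
\]
where $\mathcal P$ runs over the partitions of $[p]$ and $\psi(\beta)$ depends
only on $(\ell_i,m_i)_{i\in\beta}$. We have $\psi(\beta)=0$ unless
$\sum_{i\in\beta}m_i\ge2$ and all $\ell_i$, $i\in\beta$, have a common value
$\ell$. In that case $|\psi(\beta)|\le C/\ell$. Moreover, there are
$\nu_1=1,\nu_2,\dots,\nu_{2q}$ in the closed unit disc such that
\begin{equation}\label{eq:var}
\E y_\ell^2=\frac1\ell\sum_{j=1}^{2q}\nu_j^\ell+O(n^{-c}),\qquad\ell\le K.
\end{equation}
\end{lemma}

Both lemmata are proved in Appendix \ref{app:B}. Note that
$\E y_{\ell,m}^2\le C/\ell$.

\subsection{Proof of Theorem \ref{thm:edge}}

We work in the algebra of power series in $s$ modulo $s^{K+1}$, with the
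submultiplicative norm $\|f\|_t=\sum_{k\le K}|f_k|(1-t)^k$.

Lemma \ref{lem:diag} will be used as follows. Suppose that each coefficient
$f_k$ is a linear combination of weights of diagrams with at most two sheets and
at most $qr$ exceptional edges. Suppose also that the coefficients of this
combination depend only on the shape and are bounded by $K$. Then $f_k^2$ is a
similar combination with at most four sheets, so
\begin{equation}\label{eq:principle}
\E\|f\|_t\le\Lambda^C,\quad\text{and}\quad
\E\|f\|_t\le n^{-c}\ \text{ if only tangled diagrams occur in }f.
\end{equation}

Let $D^\circ(s)=\det(\bI-s\bB^\circ)$. Since $\bPi$ commutes with
class-preserving permutations, $\bX_k^\circ$ is obtained from $\bA_k^\circ$ as
in \eqref{eq:X}.

\begin{proposition}\label{prop:det}
With high probability,
\begin{enumerate}
\item[(i)] $\|1/D^\circ\|_t\le n^{o(1)}$;
\item[(ii)] $\Tr(\bB^\circ)^\ell=H_\ell+O(n^{-c})$ for all
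$1\le\ell\le2(\log n)^{1.4}$;
\item[(iii)] $\|(\bI-s\bB^\circ)^{-1}\|\le n^6$ for all $|s|\le1-2t$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $D^\flat$ be defined like $D^\circ$, with $\bA_k^\flat$ in place of
$\bA_k^\circ$. By \eqref{eq:cycle}, $D^\circ-D^\flat$ is a signed sum over sheets
with at least one negligible edge. By \eqref{eq:principle} and Markov's
inequality, $\|D^\circ-D^\flat\|_t\le n^{-c}$ w.h.p.

Put $x_\cy=s^{|\cy|}w(\cy)$ and
\[
H(s)=\sum_\cy\frac{|\cy|\,x_\cy}{1-x_\cy}=\sum_kH_ks^k,\qquad
\Phi(s)=\sum_{\ell,m}\frac{y_{\ell,m}}m\,s^{\ell m},
\]
so that $s\Phi'=H$. By Lemma \ref{lem:mom},
\[
\E\|\Phi\|_t\le C\sum_{\ell,m\ge1}\frac{(1-t)^{\ell m}}m
\le C\sum_{m\ge1}\frac1{tm^2}\le\frac Ct .
\]
Hence w.h.p.\ $\|\Phi\|_t\le(\log n)^{3/4}$, and then
$\|e^{\pm\Phi}\|_t\le n^{o(1)}$.

Fix a cycle $\cy$ and consider the expansion \eqref{eq:cycle} of $D^\flat$. Let
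$D_\cy$ be the sum over the sets $\mathcal C$ that are vertex-disjoint from
$\cy$. Let $D_\cy^\times$ be the sum over the sets containing a cycle that meets
$\cy$ and differs from it. Then
\[
D^\flat=(1-x_\cy)D_\cy+D_\cy^\times,\qquad
s(D^\flat)'=-\sum_\cy|\cy|\,x_\cy D_\cy .
\]
Multiply the first identity by $|\cy|x_\cy/(1-x_\cy)$, sum over $\cy$, and add
the second. We obtain
\begin{equation}\label{eq:ode}
s(D^\flat)'+D^\flat H=\sum_\cy\sum_{m\ge1}|\cy|\,x_\cy^m\,D_\cy^\times .
\end{equation}
The right side is a sum over tangled diagrams with two sheets, so its norm is at
most $n^{-c}$ w.h.p. The left side equals $e^{-\Phi}s(D^\flat e^\Phi)'$, and
$D^\flat e^\Phi$ has constant term $1$. Hence
$\|D^\flat e^\Phi-1\|_t\le n^{-c}$, and therefore
\[
D^\circ=e^{-\Phi}(1+g),\qquad\|g\|_t\le n^{-c}.
\]
This proves (i). Taking the logarithmic derivative,
\[
\sum_{\ell\ge1}s^\ell\Tr(\bB^\circ)^\ell
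=-\frac{s(D^\circ)'}{D^\circ}=H-\frac{sg'}{1+g}.
\]
The last term has norm at most $2Kn^{-c}$. Since $(1-t)^{-\ell}=n^{o(1)}$ for
$\ell\le2(\log n)^{1.4}$, we get (ii).

For (iii), replace $\bA_r^\circ$ by
$\bA_r^\circ+x\,\mathbf e_u\mathbf e_v^\top$ in $D^\circ$, and let $D_{uv}$ be
the derivative at $x=0$. It is a signed sum over sheets with exactly one
exceptional edge, carrying $\mathbf e_u\mathbf e_v^\top$. By
\eqref{eq:principle}, $\sum_{u,v}\|D_{uv}\|_t\le n^4$ w.h.p. By Jacobi's
formula, the series $-D_{uv}/D^\circ$, $u,v\in[n]$, are the entries of
\[
s(\bI-s\bB^\circ)^{-1}\bX_1^\circ\cdots\bX_{r-1}^\circ
\]
in some order. Using (i) and multiplying on the right by $\bX_r^\circ$, we find
\[
\|(\bB^\circ)^\ell\|\le n^5(1-t)^{-\ell},\qquad0\le\ell\le K.
\]
For $|s|\le1-2t$ this gives $\|(s\bB^\circ)^K\|\le n^5e^{-tK}\le1/2$. The
Neumann series therefore converges, and its norm is at most $2Kn^5$.
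\end{proof}

\begin{proposition}\label{prop:acc}
Let $\mathcal Z$ be a random multiset of at most $n$ complex numbers. Suppose
that w.h.p.\ $\mathcal Z\subset\{|z|\le1+5t\}$ and
\begin{equation}\label{eq:power}
\sum_{z\in\mathcal Z}z^\ell=H_\ell+O(n^{-c})\quad\text{for all }
(\log n)^{1.2}\le\ell\le2(\log n)^{1.4}.
\end{equation}
Then for every fixed $\varepsilon>0$, w.h.p.\ each point of the unit circle is
within distance $\varepsilon$ of $\mathcal Z$.
\end{proposition}

\begin{proof}
By a finite covering of the circle, it suffices to treat one point $\zeta$. Let
$\mathcal L$ be the set of integers in $[(\log n)^{1.3},(\log n)^{1.4}]$, and put
\[
N=\lfloor(\log n)^{1.1}\rfloor,\qquad
h=\sum_{L\in\mathcal L}\frac1L\longrightarrow\infty .
\]
For $L\in\mathcal L$ define
\[
p_L(z)=\binom{2N}N^{-1}\zeta^{-N}z^{L-N}(z+\zeta)^{2N}
=\sum_{|j|\le N}a_jz^{L+j}.
\]
Then $a_0=1$, $|a_j|\le1$ and $\sum_j|a_j|\le C\sqrt N$. Consider
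\[
U=\sum_{L\in\mathcal L}\frac{y_L}L\sum_{|j|\le N}a_jH_{L+j}.
\]
We show that $U$ is small when $\mathcal Z$ avoids $\zeta$, and that $U$ is large
w.h.p.

\emph{Step 1.} If $|z|\le1+5t$ and $|z-\zeta|\ge\varepsilon$, then
\[
\frac{|z+\zeta|^2}4=\frac{|z|^2+1}2-\frac{|z-\zeta|^2}4
\le1-\frac{\varepsilon^2}5 .
\]
Hence
$|p_L(z)|\le C\sqrt N(1+5t)^L(1-\varepsilon^2/5)^N\le n^{-2}$. Suppose that
$\mathcal Z$ has no point within distance $\varepsilon$ of $\zeta$. Then
\eqref{eq:power} gives $\sum_ja_jH_{L+j}=O(n^{-c})$ for all $L\in\mathcal L$.
Since $\E\sum_L|y_L|/L\le C$, we have $|U|\le1$ on this event, apart from a set
of probability $o(1)$.

\emph{Step 2.} Write $H_k=ky_k+Z_k$, where $Z_k$ collects the terms of
\eqref{eq:y} with $m\ge2$. Then $U=U_0+U_1+U_2$, where
\begin{gather*}
U_0=\sum_Ly_L^2,\qquad
U_1=\sum_L\sum_{j\ne0}a_j\frac{L+j}L\,y_Ly_{L+j},\\
U_2=\sum_L\frac{y_L}L\,V_L,\qquad V_L=\sum_ja_jZ_{L+j}.
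\end{gather*}
We compute their moments with Lemma \ref{lem:mom}. All the errors $O(n^{-c})$
together contribute $o(1)$.

For $|\nu|\le1$ we have
$\operatorname{Re}\sum_{L\in\mathcal L}\nu^L/L\ge-C$. Indeed, the terms with
$L|\arg\nu|\le1$ have nonnegative real part, and the sum of the others is
bounded by Abel summation. So \eqref{eq:var} gives $\E U_0\ge h-C$. Also
$\operatorname{Var}U_0\le\sum_L\E y_L^4+o(1)\le Ch$. By Chebyshev's inequality,
$U_0\ge h/2$ w.h.p.

In $\E|U_1|^2$, only terms with $\{L,L+j\}=\{L',L'+j'\}$ contribute. Thus
\[
\E|U_1|^2\le C\sqrt N\sum_LL^{-2}+o(1)=o(1).
\]

Finally, $V_L$ involves only cycles of length at most $(L+N)/2<L$. If $L<L'$,
then $y_{L'}$ is the only factor of length $L'$ in
$y_LV_Ly_{L'}\overline{V_{L'}}$, so this term does not contribute. If $L=L'$,
the expectation factorizes. The divisor bound gives
$(\E Z_k^2)^{1/2}\le C\sum_{\ell\mid k}\sqrt\ell\le k^{1/2+o(1)}$. Therefore
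\[
\E|U_2|^2\le C\sum_LL^{-3}\,\E|V_L|^2+o(1)
\le N\sum_LL^{-2+o(1)}+o(1)=o(1).
\]
So $|U|\ge h/2-1$ w.h.p. Comparing with Step 1 completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:edge}]
Proposition \ref{prop:det}(iii) gives $\spr(\bB^\circ)\le(1-2t)^{-1}$, which is
part (i). Part (ii) follows from Proposition \ref{prop:det}(ii) and Proposition
\ref{prop:acc}, applied to the spectrum of $\bB^\circ$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:out}}

Let $D(s)=\det(\bI-s\bB)$ and $\Delta(s)=\det(\bI-s\bT)$. Let $D(s;x,y)$ be the
determinant built from the matrices $\bA_k^\circ+x\bF_k+y\bar\bA_k$. Then
$D(s;1,1)=D(s)$. Also $D(s;0,1)=D^\circ(s)\Delta(s)$, because $\bar\bA_k$ acts on
class-constant vectors as $\bT_k$.

The variable $y$ enters the block cyclic matrix through a term of rank at most
$qr$, so $D(s;x,y)$ has degree at most $qr$ in $y$. Take $\bar\bA_k$ as the
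exceptional matrices. Then $D-D^\circ\Delta$ is a signed sum over sheets with at
least one edge carrying some $\bF_k$, and with at most $qr$ exceptional edges.
By \eqref{eq:principle} and Proposition \ref{prop:det}(i), the ratio
$R=D/D^\circ$ satisfies $\|R-\Delta\|_t\le n^{-c}$ w.h.p.

Next we remove the truncation. We have
\[
R(s)=\det\big(\bI-s(\bI-s\bB^\circ)^{-1}(\bB-\bB^\circ)\big),
\]
and $\bB-\bB^\circ$ has rank at most $2qr$ and norm at most $\Lambda^C$. By
Proposition \ref{prop:det}(iii), $R$ is analytic and bounded by $n^C$ on
$|s|\le1-2t$. By Cauchy's estimate, its Taylor terms of degree above $K$ sum to
at most $n^Ce^{-tK}/t$ on $|s|\le1-3t$. Hence, for some $c_*>0$,
\begin{equation}\label{eq:R}
\sup_{|s|\le1-3t}|R(s)-\Delta(s)|\le n^{-c_*}.
\end{equation}

Put $\eta=n^{-c_*/(2q)}$. The discs $\{|1-s\theta_j|<\eta\}$, $j\le q_+$, lie in
$|s|<1-3t$. In the rest of $|s|\le1-3t$ we have
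$|\Delta|\ge\eta^q>n^{-c_*}$. So $R$ has no zeros there. By Rouch\'e's theorem,
$R$ has as many zeros as $\Delta$ in each connected component of the union of
the discs. Each component has relative diameter $O(\eta)$. The zeros of $R$ in
$|s|\le1-3t$ are the reciprocals of the eigenvalues of $\bB$ of modulus at least
$(1-3t)^{-1}$, so (i) follows.

Let $\mathcal Z$ consist of the remaining eigenvalues of $\bB$. On the annulus
$1-5t\le|s|\le1-3t$, the function $|\Delta|$ is bounded below, so
$R/\Delta=1+O(n^{-c})$. Hence the logarithmic derivative of $R/\Delta$ is
$O(n^{-c}/t)$ on the circle $|s|=s_1:=1-4t$. If $f(s)=\prod_i(1-sz_i)$ has no
zero on this circle and $\ell\ge1$, then
\[
-\frac1{2\pi\mathrm i}\oint_{|s|=s_1}\frac{f'(s)}{f(s)}\,s^{-\ell}\,ds
=\sum_{|z_i|<1/s_1}z_i^\ell .
\]
Applying this to $D=D^\circ\cdot\Delta\cdot(R/\Delta)$ gives
\[
\sum_{z\in\mathcal Z}z^\ell
=\Tr(\bB^\circ)^\ell+\sum_{j>q_+}\theta_j^\ell
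+O\big(n^{-c}t^{-1}s_1^{-\ell}\big).
\]
For $\ell$ as in \eqref{eq:power}, the last two terms are $O(n^{-c})$. Now (ii)
follows from Proposition \ref{prop:det}(ii) and Proposition \ref{prop:acc}.
\qed

\subsection{Proofs of the applications}

\begin{proof}[Proof of Corollary \ref{cor:null}]
Each $\bX_k$ fixes the constant vector, so it is block triangular with diagonal
blocks $1$ and $\bX_k^\circ|_{\mathbf 1^\perp}$. Hence
$|\lambda_2(\bB)|=\spr(\bB^\circ)$, and Theorem \ref{thm:edge} applies.

For the second claim, regard $\bQ$ as a cross-kernel. Then $\bX_1$ is conjugate
to a matrix with the law of $\bP\bQ$. Each row of $\bQ$ has $n^{o(1)}$ nonzero
entries, so $\|\bQ\|_{\HS}\ge n^{-o(1)}$, while $\|\bQ\|=1$. Each column has at
most $1/\|\bQ\|_{\HS}$ entries above $\|\bQ\|_{\HS}$. Thus Assumption \ref{ass}
holds with $\delta/2$ in place of $\delta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nb}]
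Take $q=1$ and two self-kernels on the half-edges. Let $\bA_1$ be the matrix of a
fixed perfect matching. Let $\bA_2(e,f)=1$ if $e\ne f$ belong to the same vertex,
and $0$ otherwise. Up to conjugation, $\bB$ has the law of the non-backtracking
matrix. Here $\bT=\alpha$ and $\rho=\sqrt\alpha$, and Assumption \ref{ass} holds
with $\mu_1=1$ and $\mu_2=\sqrt\alpha$. Apply Theorem \ref{thm:out}.

Given its degrees, $G(N,\alpha/N)$ is the configuration model conditioned to be
simple. W.h.p.\ its degrees are at most $\log N$ and satisfy
$\sum d_v(d_v-1)/\sum d_v\to\alpha$. For such degrees the probability of being
simple is bounded below \cite{Jan}, so the conclusion carries over.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:test}]
The entries of $\bA_k$ are $0$ or $1/\kappa_k$, so $\bS_k=\bT_k/\kappa_k$. Since
$\bT$ is stochastic, $\rho=\kappa^{-1/2}$. Take $\mu_k=\kappa_k^{-1/2}$. No entry
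exceeds $\mu_k$, and the Schur test gives
$\|\bA_k\|^2\le n^{2c_0}/\kappa_k$. Now apply Corollary \ref{cor:null} for (i)
and Theorem \ref{thm:out} for (ii), conditionally on the kernels.
\end{proof}

\section{Discussion}\label{sec:disc}

We have shown that the edge of the AD spectrum is a circle whose radius can be
read off from the single-sensor kernels, and that shared labels become visible
exactly when they cross it. Several questions remain.

First, the zero diagonal matters. With positive self-affinities, as in
\cite{DW}, two positive definite kernels give a real spectrum, so the edge
cannot be a circle. Our theorems do not cover that version of the algorithm.
Second, we locate the boundary of the spectrum but do not find the density of
eigenvalues inside it. Third, the latent variable takes finitely many values
here. A common manifold would call for integral operators in place of $\bT$ and
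$\bS_k$. Finally, our exponent $c_0$ is small. A larger one would admit wider
bandwidths and nearest neighbour graphs with stronger hubs.

\begin{thebibliography}{99}

\bibitem{ACDGM} B.~Au, G.~C\'ebron, A.~Dahlqvist, F.~Gabriel and C.~Male,
Freeness over the diagonal for large random matrices, \emph{Ann. Probab.} 49
(2021).

\bibitem{Bha} R.~Bhatia, \emph{Matrix Analysis}, Springer, 1997.

\bibitem{BCG} C.~Bordenave, D.~Chafa\"i and D.~Garc\'ia-Zelada, Convergence of
the spectral radius of a random matrix through its characteristic polynomial,
\emph{Probab. Theory Related Fields} 182 (2022).

\bibitem{BC} C.~Bordenave and B.~Collins, Eigenvalues of random lifts and
polynomials of random permutation matrices, \emph{Ann. of Math.} 190 (2019).

\bibitem{BLM} C.~Bordenave, M.~Lelarge and L.~Massouli\'e, Nonbacktracking
spectrum of random graphs: community detection and nonregular Ramanujan graphs,
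\emph{Ann. Probab.} 46 (2018).

\bibitem{BQZ} C.~Bordenave, Y.~Qiu and Y.~Zhang, Spectral gap of sparse
bistochastic matrices with exchangeable rows, \emph{Ann. Inst. Henri Poincar\'e
Probab. Stat.} 56 (2020); arXiv:1805.06205.

\bibitem{BZ} C.~Bordenave and Y.~Zhu, A second eigenvalue lower bound for the
directed configuration model, arXiv:2611.07104.

\bibitem{Cook} N.~Cook, The circular law for random regular digraphs,
\emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 55 (2019).

\bibitem{Coste} S.~Coste, The spectral gap of sparse random digraphs,
\emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 57 (2021).

\bibitem{Coste2} S.~Coste, Sparse matrices: convergence of the characteristic
polynomial seen from infinity, \emph{Electron. J. Probab.} 28 (2023).

\bibitem{CLZ} S.~Coste, G.~Lambert and Y.~Zhu, The characteristic polynomial of
sums of random permutations and regular digraphs, \emph{Int. Math. Res. Not.}
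(2024).

\bibitem{DW} X.~Ding and H.-T.~Wu, On the spectral property of kernel-based
sensor fusion algorithms of high dimensional data, arXiv:1909.11734.

\bibitem{DW2} X.~Ding and H.-T.~Wu, How do kernel-based sensor fusion algorithms
behave under high dimensional noise?, arXiv:2111.10940.

\bibitem{EW} N.~El Karoui and H.-T.~Wu, Graph connection Laplacian methods can
be made robust to noise, \emph{Ann. Statist.} 44 (2016).

\bibitem{HL} U.~Haagerup and F.~Larsen, Brown's spectral distribution measure
for $R$-diagonal elements in finite von Neumann algebras, \emph{J. Funct. Anal.}
176 (2000).

\bibitem{Hot} H.~Hotelling, Relations between two sets of variates,
\emph{Biometrika} 28 (1936).

\bibitem{Jan} S.~Janson, The probability that a random multigraph is simple,
\emph{Combin. Probab. Comput.} 18 (2009).

\bibitem{Lahat} D.~Lahat, T.~Adali and C.~Jutten, Multimodal data fusion: an
overview of methods, challenges, and prospects, \emph{Proc. IEEE} 103 (2015).

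\bibitem{LT} R.~R.~Lederman and R.~Talmon, Learning the geometry of common
latent variables using alternating-diffusion, \emph{Appl. Comput. Harmon. Anal.}
44 (2018).

\bibitem{LLTTY} A.~Litvak, A.~Lytova, K.~Tikhomirov, N.~Tomczak-Jaegermann and
P.~Youssef, Circular law for sparse random regular digraphs, \emph{J. Eur. Math.
Soc.} 23 (2021).

\bibitem{Male} C.~Male, Traffic distributions and independence: permutation
invariant random matrices and the three notions of independence, \emph{Mem.
Amer. Math. Soc.} 267 (2020).

\bibitem{Mas} L.~Massouli\'e, Community detection thresholds and the weak
Ramanujan property, \emph{Proc. STOC} (2014).

\bibitem{MWL} T.~Michaeli, W.~Wang and K.~Livescu, Nonparametric canonical
correlation analysis, \emph{Proc. ICML} (2016).

\bibitem{MS} J.~A.~Mingo and R.~Speicher, Sharp bounds for sums associated to
graphs of matrices, \emph{J. Funct. Anal.} 262 (2012).

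\bibitem{Stone} C.~J.~Stone, Consistent nonparametric regression, \emph{Ann.
Statist.} 5 (1977).

\end{thebibliography}

\appendix

\section{Proof of Lemma \ref{lem:dec}}\label{app:A}

Divide $\bA_k$ by $\mu_k$, so that $\rho=1$ and $\|\bA_k\|\le n^{c_0}$. Call a
position $(i,j)$ \emph{heavy} if $|\bA_k(i,j)|>1$.

The matrices $\bar\bA_k$ and $\bF_k$ have rank at most $2q$ and norm at most
$2n^{c_0}$. Hence their Frobenius norms, and the absolute sums of their diagonal
entries, are $O(n^{c_0})$. The entries of $\bar\bA_k$ are $O(n^{c_0-1})$. The
block sums of $\bF_k$ and of $\bA_k-\bar\bA_k$ vanish.

Let $\bN_k$ agree with $\bA_k-\bar\bA_k$ at the heavy positions and, for a
self-kernel, on the diagonal. Let it vanish elsewhere. Define
\[
\bA_k^\flat=\bA_k-\bar\bA_k-\bN_k,\qquad\bA_k^\sharp=\bN_k-\bF_k .
\]
The entries of $\bA_k^\flat$ are at most $1+n^{-1/2}$ in absolute value, and for
a self-kernel its diagonal is zero.

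Every row and column of $\bA_k$ has squared Euclidean norm at most $n^{2c_0}$.
So the rows and columns of $\bN_k$, and of $(\bA_k^\flat)^{\circ m}$ for
$2\le m\le K$, have $\ell^1$ norm $O(n^{2c_0})$. By the Schur test, these
matrices have operator norm $O(n^{2c_0})$, and so do $\bA_k^\flat$ and
$\bA_k^\sharp$. By Assumption \ref{ass}(ii), the absolute values and the squares
of the entries of $\bN_k$ both sum to $O(n^{2c_0+1-\delta})$. This proves
(a)--(c), with room to spare.

If $\bA_k^\flat$ is replaced by $\bA_k$ in the definition of $\widehat\bS$, the
result is conjugate to $\bS_1\cdots\bS_r$ and has spectral radius $1$. Since
$\|\bA_k-\bA_k^\flat\|_F=O(n^{c_0+(1-\delta)/2})$, this replacement changes
$\widehat\bS$ by at most $\Lambda^Cn^{-\delta/2}$. The spectra of $q\times q$
matrices $\bM,\bM'$ are within Hausdorff distance
$(\|\bM\|+\|\bM'\|)^{1-1/q}\|\bM-\bM'\|^{1/q}$ \cite[Chapter VIII]{Bha}. Hence
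$\spr(\widehat\bS)=1+O(n^{-c})$. Multiplying $\bA_1$ and all its parts by a
factor $1+O(n^{-c})$ gives (d) and preserves (a)--(c). \qed

\section{Technical proofs of Lemmata \ref{lem:diag} and \ref{lem:mom}}\label{app:B}

\subsection{Proof of Lemma \ref{lem:diag}}\mbox{}

\emph{Step 1. An expansion over ports.} Fix a diagram of shape $\sigma$, and let
$V$ be the set of samples it visits. The \emph{ports} of an edge from $(k,i)$ to
$(k+1,j)$ are the pairs $(i,\pi_k)$ and $(j,\pi_k')$. For a self-kernel, $\pi_k$
and $\pi_k'$ are the same symbol. Let $G$ be the multigraph whose vertices are
the ports and whose edges are the edges of all the sheets.

The graph $G$ has at most $8rK$ ports. Each port meets at most eight edge ends,
two from each sheet. Since $\pi_{k-1}'$ and $\pi_k$ are different permutations,
a cycle always enters and leaves a sample through different ports. So the number
$\deg i$ of ports at a sample $i\in V$ lies between $2$ and $2r$.

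The value $\val(\sigma)$ is $|\Aut\sigma|^{-1}$ times the sum of the expected
weights over all injections $V\to[n]$. Sort these by the induced class map
$a:V\to[q]$. Given $a$, each permutation sends its ports to uniformly chosen
distinct indices in the right classes, independently of the other permutations.
Each falling factorial that appears is the corresponding power of $n_b$ times
$1+O(K^2/n)$. Thus
\[
\val(\sigma)=\frac1{|\Aut\sigma|}\sum_a\Big(1+O\Big(\frac{K^2}n\Big)\Big)
\prod_{i\in V}n_{a(i)}^{1-\deg i}
\sum_\varphi\prod_e\bM_e\big(\varphi(e_-),\varphi(e_+)\big).
\]
Here $\varphi$ maps each port $(i,\pi)$ into $I_{a(i)}$ and is injective on the
ports of each permutation.

The indicator of this injectivity equals
$\sum_\tau\sgn(\tau)\mathbf 1\{\varphi\circ\tau=\varphi\}$, where $\tau$ runs
over the permutations of the ports that preserve the second coordinate. Let
$G/\tau$ be obtained by identifying the ports in each cycle of $\tau$. We get
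\begin{equation}\label{eq:val}
\val(\sigma)=\frac1{|\Aut\sigma|}\sum_\tau\sgn(\tau)\sum_a
\Big(1+O\Big(\frac{K^2}n\Big)\Big)
\prod_{i\in V}n_{a(i)}^{1-(\deg i)/2}\prod_\Gamma\omega_\Gamma .
\end{equation}
The last product is over the components $\Gamma$ of $G/\tau$. The number
$\omega_\Gamma$ is the graph sum of $\Gamma$, with each index restricted to its
class, divided by $\prod_{(i,\pi)\in\Gamma}n_{a(i)}^{1/2}$. It is zero if ports
of different classes are identified.

\emph{Step 2. Bounds for the components.} Call $\Gamma$ a \emph{link} if it
consists of exactly two ports, not identified, and has no loop. Otherwise call it
a \emph{knot}. We claim that a knot containing $p$ ports satisfies
\begin{equation}\label{eq:knot}
|\omega_\Gamma|\le\Lambda^{Cp}n^{-p/18}.
\end{equation}
It has at most $4p$ edges.

If $p\le2$, it contains a loop, which must come from a self-kernel. Sum over the
index of the loop using the diagonal bound in Lemma \ref{lem:dec}(a). If there is
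a second vertex, sum over its index using that rows and columns have $\ell^1$
norm at most $\Lambda\sqrt n$. In both cases
$|\omega_\Gamma|\le\Lambda^Cn^{-1/2}$.

If $p\ge3$, apply Theorem \ref{thm:MS}. When $f\le2$, the power of $n$ in
$\omega_\Gamma$ is $1-p/2\le-p/6$. When $f\ge3$, every leaf is joined by a bridge
to a port in a non-leaf component, and each port serves at most eight leaves. So
$p\ge f+f/8$, and the power is $(f-p)/2\le-p/18$. This proves \eqref{eq:knot}.

We divide links into three types.
\begin{itemize}
\item A link is \emph{bad} if it has a negligible edge, or if it consists of a
single regular edge of multiplicity one. Then
$|\omega_\Gamma|\le\Lambda^Cn^{-\delta/2}$. For a single edge this is the bound
on block sums in Lemma \ref{lem:dec}(c). Otherwise, apply the Cauchy--Schwarz
inequality to the negligible edge and one other edge, and use the Frobenius
bound.
\item A link is \emph{exceptional} if it is not bad and has an exceptional edge.
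Then $|\omega_\Gamma|\le\Lambda^C$, by the operator norm bound for a single edge
and by Cauchy--Schwarz otherwise. There are at most $2qr$ such links.
\item The other links are \emph{good}. Their edges are regular, with total
multiplicity at least two.
\end{itemize}

A port is \emph{defective} if it lies in a knot, lies in a bad link, or belongs
to a sample with $\deg i\ge3$. Such a sample contributes at most
$(\gamma n)^{-(\deg i)/6}$ to \eqref{eq:val}. Let $j$ be the number of defective
ports and $c_1=\min(1/18,\delta/4)$. The samples and all the components other
than good links together contribute at most
\begin{equation}\label{eq:gain}
\Lambda^{C(j+1)}n^{-c_1j}.
\end{equation}

\emph{Step 3. Chains and rings.} Call a sample \emph{plain} if it has exactly two
ports and both lie in good links. At most $j+4qr$ samples are not plain. Joined
through plain samples, the good links form closed \emph{rings} and at most
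$C(j+1)$ \emph{chains}, which end at non-plain samples.

A cycle that enters a plain sample through one port leaves through the other. So
the edges of a chain or ring split into \emph{strands} that run along its whole
length. Along a strand, the multiplicity is constant and the colours advance
cyclically. In particular, a ring has $r\ell$ links for some $\ell\le K$, which we
call its length.

Every chain or ring has two strands, or one strand of multiplicity at least two,
which we count twice. Keep these two strands and bound all other factors by Lemma
\ref{lem:dec}(b). Over the whole diagram this costs at most
$(1+n^{-c})^{4rK}\le2$. Now apply Cauchy--Schwarz, first within each link and then
over the classes of the plain samples. Each of the two strands produces a product
$\widehat\bS_k\widehat\bS_{k+1}\cdots$, read in its own direction.

A ring of length $\ell$ therefore contributes at most
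$\Tr\widehat\bS^\ell\le q$. A chain contributes at most the largest entry of such
a product. This is at most $\Lambda^C$, because the Schur triangular form and
$\spr(\widehat\bS)=1$ give
$\|\widehat\bS^\ell\|\le C(1+\ell\|\widehat\bS\|)^{q-1}$.

Combine these bounds with \eqref{eq:gain} and sum over the classes of the
non-plain samples. For fixed $(\sigma,\tau)$, the sum over $a$ in \eqref{eq:val},
with absolute values inside, is at most
\begin{equation}\label{eq:pair}
\Lambda^{C(j+1)}n^{-c_1j}\,q^{\#\text{rings}}.
\end{equation}

\emph{Step 4. Summation.} Summing over $\sigma$ and $\tau$ with weight
$|\Aut\sigma|^{-1}$ is the same as summing over isomorphism classes of pairs
$(\sigma,\tau)$ with weight $|\Aut(\sigma,\tau)|^{-1}$. Such a class is determined
by its rings and by the following data:
\begin{itemize}
\item the number of sheets and their multiplicities;
\item the non-plain samples and the edges outside good links, with their sheets
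and decorations;
\item the permutation $\tau$, which moves only ports in knots;
\item the two ends, the number of links and the strands of each chain.
\end{itemize}
Since $j\le8rK$, there are at most $K^{C(j+1)}$ choices of these data.

A ring is determined by its length and by the sheets and directions of its
strands. So there are at most $2^8$ types of ring of each length. The $\ell$
rotations of a ring of length $\ell$, and the permutations of rings of the same
type, are automorphisms. The weighted sum over all multisets of rings is
therefore at most
\[
\prod_{\ell\le K}\Big(\sum_{m\ge0}\frac{(q/\ell)^m}{m!}\Big)^{2^8}
=\exp\Big(2^8q\sum_{\ell\le K}\frac1\ell\Big)\le K^C .
\]
By \eqref{eq:pair}, the pairs with $j$ defective ports contribute at most
$\Lambda^{C(j+1)}n^{-c_1j}$ in total. For small $c_0$, the sum over $j\ge0$ is at
most $\Lambda^C$, and the sum over $j\ge1$ is at most $n^{-c}$.

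It remains to see that tangled shapes occur only with $j\ge1$. If $j=0$, then
$\tau$ is the identity and every component of $G$ is a link without negligible
edges. A cycle through a vertex $(k,i)$ leaves it by the port $(i,\pi_k)$, and the
link at this port determines the next vertex. Hence two cycles that share a
vertex coincide, and $\sigma$ is not tangled. \qed

\subsection{Proof of Lemma \ref{lem:mom}}

The expectation is the sum of $\val(\sigma)$ over the shapes with $p$ sheets, in
which sheet $i$ is one regular cycle of length $\ell_i$ and multiplicity $m_i$.
By Step 4, the terms of \eqref{eq:val} with $j\ge1$ and the factors
$1+O(K^2/n)$ produce an error $O(n^{-c})$.

A term with $j=0$ is a disjoint union of rings, and each cycle goes once around
one ring. It is specified by a partition $\mathcal P$ of the cycles and, in each
block, by the relative directions of the cycles. The cycles in a block have a
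common length $\ell$ and total multiplicity at least two. The sheets are ordered,
so the only automorphisms are the rotations of the rings.

Let $\psi(\beta)$ be $1/\ell$ times the sum of the ring contributions over the
possible relative directions. This gives the stated formula, and Step 3 gives
$|\psi(\beta)|\le C/\ell$.

Finally, consider two cycles of multiplicity one. In the same direction they
contribute $\Tr\widehat\bS^\ell$. Opposite directions are possible only when
$r=2$ and both factors are self-kernels. In that case they contribute
$\Tr(\bS')^\ell$, where $\bS'=\bS_1'\bS_2'$ and
\[
\bS_k'(a,b)=(n_an_b)^{-1/2}\sum_{i\in I_a,\,j\in I_b}
\bA_k^\flat(i,j)\bA_k^\flat(j,i).
\]
In all other cases put $\bS'=0$. As in Step 3,
$|\Tr(\bS')^\ell|\le\Tr\widehat\bS^\ell\le q$ for every $\ell\ge1$, so
$\spr(\bS')\le1$. By the Perron--Frobenius theorem, $1$ is an eigenvalue of
$\widehat\bS$. Taking $\nu_1,\dots,\nu_{2q}$ to be the eigenvalues of
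$\widehat\bS$ and $\bS'$ proves \eqref{eq:var}. \qed

\end{document}
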